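\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Coro}[Theorem]{Corollary}
\newtheorem{defi}{Definition}
\newtheorem{assumpt}{Assumption}
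\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\title{Inelastic collisions and radiating instabilities of bound-states for Hamiltonian Schr\"odinger systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider Hamiltonian Schr\"odinger systems on $\R^3$ with a nonlinearity of cubic order, including the scalar equation. We prove that the collision of two linearly stable radial bound-states is \emph{never elastic}, whatever their sizes, phases, relative speed and impact parameter. The only structural condition is that the cubic term couples the two waves. For $iu_t+\Delta u+g(|u|^2)u=0$, this means $g'(0)\neq0$. The same mechanism shows that a solution which leaves a bound-state exponentially fast cannot remain localized. In particular, no such solution is homoclinic or heteroclinic.

\vskip10pt
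\noindent\textbf{Keywords}: semilinear Schr\"odinger systems; bound-states; soliton collisions; radiation.
\vskip10pt
\noindent\textbf{AMS Subject Classification 2020}: 35Q55, 35C08, 35B40, 35B60.
\end{abstract}

\section{Introduction}

This paper concerns the Hamiltonian systems
\begin{equation}\label{sys}
i\lambda_j\partial_tu_j+\Delta u_j-\beta_ju_j=f_j(\bu),\qquad j=1,\dots,m,\quad (t,x)\in\R\times\R^3,
\end{equation}
where $m\ge1$, $\lambda_j>0$, $\beta_j\in\R$ and $f=\nabla F$ is the real gradient of a function $F:\C^m\to\R$. A gauge invariance of $F$ allows for bound-states
$$\bR(t,x)=(e^{i\omega_1t}Q_1(x),\dots,e^{i\omega_mt}Q_m(x)),$$
and, when the system is Galilean invariant, these can be set in motion at any velocity.

Correia, Oliveira and Silva \cite{COS} gave a general criterion for the orbital instability of ground-states of such systems, based on the exchange of mass between components. A stability theory of this kind leads to two questions. If a bound-state is stable, does it behave like a particle, so that two of them can collide and emerge intact? If it is unstable, can the solution which leaves it come back, or settle on another localized state, without loss? Both questions ask whether a nontrivial event can take place with exactly zero radiation.

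For the one-dimensional cubic equation, collisions are elastic \cite{ZS}. This is expected to fail for non-integrable models, but proofs are scarce (see the survey \cite{Martel}). Martel and Merle proved inelasticity for the quartic gKdV equation when one soliton is small \cite{MM1} or when the two are nearly equal \cite{MM2}, and Mu\~noz \cite{Munoz} treated small solitons for general gKdV nonlinearities. Martel and Merle \cite{MM3} also proved inelasticity for the energy-critical wave equation in dimension five, using channels of energy and the algebraic decay of the solitons. For Schr\"odinger equations, incoming multi-solitons were constructed in \cite{MM0,CMM,CLC}. Their collisions have been described in perturbative regimes: at high speed \cite{AFS} and, in dimension one, for a small soliton hitting a large one \cite{Perelman} and for slow solitons of equal mass \cite{Moutinho}. We know of no proof of inelasticity for a Schr\"odinger equation in dimension larger than one. At moderate speeds there is no approximate solution to compute with, and at low speeds the defect may be smaller than any power of the speed.

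The second question has been answered for the ground-state of the scalar cubic equation by Duyckaerts and Roudenko \cite{DR} and by the one-pass theorem of Nakanishi and Schlag \cite{NS}. These results rest on the sign of the Virial functional near the ground-state energy. No such sign is available for excited states or for general nonlinearities.

We treat both questions without describing the solution at intermediate times. Suppose that nothing is emitted in some direction. We show that the solution then decays exponentially in that direction, and that a Fourier--Laplace transform of the nonlinear term vanishes on a large piece of the complex characteristic variety. The first singularity of this transform is determined by the remote past, when the tail of one bound-state is scattered by the other. That scattering would have to be trivial, and we prove that it is not.

Several ingredients come from elsewhere. The radiation term, and the use of the past for incoming waves and of the future for outgoing ones, are as in Tao \cite{Tao} (see \cite{LS,HJW} for later developments). Exponentially weighted estimates by frequency splitting are due to Kenig, Ponce and Vega \cite{KPV1,KPV2} (see also \cite{IK}). Improving decay by division in the complex domain is classical for Rellich-type theorems \cite{Hormander}. Our comparison of the Born term with the rest of a scattering amplitude follows Lehmann \cite{Lehmann}. The conclusion is a classical analogue of Aks' theorem that scattering implies production in quantum field theory \cite{Aks}.

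We now introduce the assumptions. The first one is in force throughout the paper.

\begin{assumpt}[Cubic order]
$F\in C^\infty(\C^m;\R)$ and $|D^kF(\mathbf z)|\le C|\mathbf z|^{4-k}$ for $0\le k\le 3$.
\end{assumpt}

Under this assumption, \eqref{sys} is locally well-posed in $H^1$ (see \cite[Chapter 4]{Cazenave}). Let $U(t)$ be the linear flow. If a solution is bounded in $H^1$ for $t\ge0$, then $f(\bu)$ is bounded in $L^1$. By Duhamel's formula and the $t^{-3/2}$ decay of $U(t)$, the \emph{radiation}
$$\bu_+=\operatorname*{weak-lim}_{t\to+\infty}U(-t)\bu(t)\in H^1$$
exists. The same holds for any $H^1$-bounded solution of the linear system with a source bounded in $L^1$.

\begin{defi}[Silence]
Let $e$ be a unit vector and $c>0$. We say that $\bu$ is silent in the direction $e$ beyond the speed $c$ if
$$\widehat u_{+,j}(\xi)=0\ \text{ for }\ 2\xi\cdot e>\lambda_jc\quad(1\le j\le m),\qquad\text{and}\qquad\lim_{t\to+\infty}\|\bu(t)\|_{L^4(x\cdot e>ct)}=0.$$
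\end{defi}

Thus neither free waves nor concentrated ones escape through the moving half-space. Testing against free waves, and interpolating with the $H^1$ bound, one sees that
\begin{equation}\label{masssilent}
\lim_{t\to+\infty}\|\bu(t)\|_{L^2(x\cdot e>ct)}=0\quad\Longrightarrow\quad\bu\text{ is silent in the direction $e$ beyond the speed $c$.}
\end{equation}

The next two assumptions are used only for collisions.

\begin{assumpt}[Galilean invariance and radial profiles]
$\lambda_j=1$ and $\beta_j=0$ for all $j$, and $F(e^{i\theta}\mathbf z)=F(\mathbf z)$. The profiles $\bQ_1,\bQ_2\in H^1\setminus\{0\}$ are radial solutions of $\Delta\bQ_n-\kappa_n^2\bQ_n=f(\bQ_n)$, labelled so that $\kappa_1\ge\kappa_2>0$.
\end{assumpt}

The profiles need not be real or of least action. They are smooth, and the ordinary differential equation for $r\bQ_n$, $r=|x|$, gives
\begin{equation}\label{tail}
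|\bQ_n|+|\nabla\bQ_n|\lesssim e^{-\kappa_nr},\qquad \bQ_n=\ba_n\frac{e^{-\kappa_nr}}{r}+O\Big(\frac{e^{-2\kappa_nr}}r\Big),\qquad \ba_n\in\C^m\setminus\{0\}.
\end{equation}
Let $f^{(3)}$ be the cubic term in the Taylor expansion of $f$ at $0$.

\begin{assumpt}[Coupling]
The $\C$-linear part of $Df^{(3)}(\ba_1)$ does not annihilate $\ba_2$:
$$\mathbf d:=\tfrac12\big(Df^{(3)}(\ba_1)\ba_2-iDf^{(3)}(\ba_1)(i\ba_2)\big)\neq0 .$$
\end{assumpt}

Some condition of this type is necessary, since bound-states living in uncoupled components pass through each other. By Galilean invariance, we may put the first bound-state at rest at the origin. Absorbing the phases into the profiles, we write
$$\bR_1=e^{i\kappa_1^2t}\bQ_1(x),\qquad \bR_2=e^{i(v\cdot x/2-|v|^2t/4+\kappa_2^2t)}\bQ_2(x-p-vt),\qquad v\neq0,\ p\in\R^3.$$
As $t\to-\infty$, their interaction decays at the exponential rate $\kappa_2|v|$. We call \emph{incoming two-soliton} a solution of \eqref{sys} such that
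\begin{equation}\label{incoming}
\|\bu(t)-\bR_1(t)-\bR_2(t)\|_{H^1}=O(e^{\mu t})\quad\text{as }t\to-\infty,\quad\text{for every }\mu<\kappa_2|v|.
\end{equation}

\begin{Theorem}\label{main}
Under Assumptions 1--3, let $\bu$ be an incoming two-soliton which is global and bounded in $H^1$. Then, for every unit vector $e\perp v$ and every $c\in(0,|v|)$, $\bu$ is not silent in the direction $e$ beyond the speed $c$. In particular,
$$\limsup_{t\to+\infty}\int_{x\cdot e>ct}|\bu(t,x)|^2dx>0 .$$
\end{Theorem}

The theorem has no spectral hypothesis. Stability only enters in the construction of the incoming solution. Let $\nu_*<\infty$ be the infimum of those $\nu>0$ for which the linearized flows around both bound-states are $O(e^{\nu t})$ on $L^2$ for $t\ge0$. We call the bound-states \emph{linearly stable} if $\nu_*=0$.

\begin{Prop}[Incoming two-solitons]\label{exist}
Under Assumptions 1 and 2, suppose that $\kappa_2|v|>\nu_*$. Then an incoming two-soliton exists, and it may be taken axially symmetric if $p\in\R v$. Moreover, any solution which converges in $H^1$ to $\bR_1+\bR_2$ as $t\to-\infty$, at some exponential rate larger than $\nu_*$, satisfies \eqref{incoming}.
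\end{Prop}

For linearly stable bound-states, this covers every $v\ne0$ and every exponentially convergent two-soliton.

\begin{Coro}[Inelasticity]\label{inelastic}
Under Assumptions 1--3, let $\bu$ be an incoming two-soliton. Let $\bR_1^+,\dots,\bR_N^+$ be travelling bound-states with arbitrary nonzero $H^1$ profiles and distinct velocities $v_n^+$. It is impossible that $\bu$ be global and satisfy
\begin{equation}\label{outgoing}
\lim_{t\to+\infty}\Big\|\bu(t)-\sum_{n=1}^N\bR_n^+(t)\Big\|_{H^1}=0
\end{equation}
in each of the following cases:
\begin{enumerate}
\item $N\le2$;
\item each $v_n^+$ is at distance less than $|v|$ from the line $\R v$;
\item $\bu$ is axially symmetric about $\R v$ (head-on collision).
\end{enumerate}
In the last case, $\bu_+\neq0$ whenever $\bu$ is global and bounded in $H^1$.
\end{Coro}

We turn to instabilities. Here the coefficients $\lambda_j,\beta_j$ are arbitrary, and neither symmetry nor minimality is required of the bound-state.

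\begin{Theorem}[Instabilities radiate]\label{unstable}
Let $\bR$ be a bound-state of \eqref{sys} with $H^1$ profile and $|\bR|\lesssim e^{-\kappa|x|}$ for some $\kappa>0$. Let $\bu\neq\bR$ be a global solution, bounded in $H^1$, such that $\|\bu(t)-\bR(t)\|_{H^1}=O(e^{\mu_0t})$ as $t\to-\infty$ for some $\mu_0>0$. If $e$ is a unit vector and
\begin{equation}\label{tight}
\lim_{\ell\to+\infty}\ \sup_{t\ge0}\|\bu(t)\|_{L^4(x\cdot e>\ell)}=0,
\end{equation}
then $\widehat{\bu}_+$ does not vanish identically on $\{\xi\cdot e>0\}$. In particular, $\{\bu(t)\}_{t\ge0}$ is never precompact in $L^2$, and $\bu_+\ne0$ if $\bu$ is radial.
\end{Theorem}

\begin{remark}
The results are qualitative: they give no lower bound on the emitted mass. For a collision which is not head-on, we do not exclude a break-up without radiation into three or more bound-states with large transversal speeds. The proofs use the dimension and the cubic order, so the quadratic models of \cite{COS} are not covered.
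\end{remark}

Let us see what the hypotheses mean in some standard models.

\begin{example}[Scalar equations]
Consider $iu_t+\Delta u+g(|u|^2)u=0$, subject to Assumption 1. Here $\mathbf d=-2g'(0)|a_1|^2a_2$, so Assumption 3 reads $g'(0)\neq0$. For real profiles, the spectral mapping theorem of \cite{GJLS} shows that $\nu_*=0$ exactly when the linearized operators have purely imaginary spectrum. For the saturable nonlinearity $g(s)=s/(1+s)$, all solutions are global and bounded in $H^1$, and \emph{every collision of two linearly stable ground-states is inelastic}. For the cubic equation $g(s)=s$, Proposition \ref{exist} and Corollary \ref{inelastic} apply to any two radial bound-states when $|v|>\nu_*/\kappa_2$, and Theorem \ref{unstable} applies to all excited states.
\end{example}

\begin{example}[Two-component condensates]
Consider
$$\left\{\begin{array}{l}
i\partial_tu_1+\Delta u_1+\Omega u_2+(g_{11}|u_1|^2+g_{12}|u_2|^2)u_1=0,\\
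i\partial_tu_2+\Delta u_2+\Omega u_1+(g_{12}|u_1|^2+g_{22}|u_2|^2)u_2=0,
\end{array}\right.\qquad g_{jk}>0.$$
A constant rotation of the components diagonalizes the linear coupling, so Theorem \ref{unstable} applies for all $\Omega\in\R$. If $\Omega=0$, $\ba_1=(a,b)$ and $\ba_2=(a',b')$, then
$$-\overline{\ba_2}\cdot\mathbf d=2g_{11}|aa'|^2+g_{12}|ab'+ba'|^2+2g_{22}|bb'|^2>0 .$$
Hence Assumption 3 holds for any two radial bound-states.
\end{example}

\begin{example}[Third-harmonic generation]
The cubic system of \cite[Example 3]{COS} has the form \eqref{sys} with $(\lambda_1,\lambda_2)=(1,\sigma)$. Theorem \ref{unstable} applies for every $\sigma>0$, with or without mass resonance.
\end{example}

\section{Inelasticity of collisions}

We choose coordinates in which $e=e_3$, and we write $y=x_3$. Set
$$X=L^4+L^8,\qquad X'=L^{4/3}\cap L^{8/7},\qquad \mathsf k(\tau)=\min(|\tau|^{-3/4},|\tau|^{-9/8})\in L^1(\R).$$
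If $\phi:\R\to\C$ has supremum and total variation at most $2$, then $\phi(D_y)$ is a superposition of half-line multipliers. It is therefore bounded on $L^4$ and $L^8$, with an absolute constant. The dispersive estimate gives
\begin{equation}\label{disp}
\|\phi(D_y)e^{i\tau\Delta}\|_{L^{4/3}\to L^4}\lesssim|\tau|^{-3/4},\qquad \|\phi(D_y)e^{i\tau\Delta}\|_{X'\to X}\lesssim\mathsf k(\tau).
\end{equation}
We record the exponential decay of solutions and of sources through the sets
\begin{align*}
\cA(\bw)&=\Big\{(\alpha,\mu)\in\R^2:\ \sup_{t\in\R}\|e^{\alpha y-\mu t}\bw(t)\|_{L^4}<\infty\Big\},\\
\cA'(\bS)&=\Big\{(\alpha,\mu)\in\R^2:\ \sup_{t\in\R}\|e^{\alpha y-\mu t}\bS(t)\|_{L^1\cap L^{4/3}}<\infty\Big\}.
\end{align*}
By H\"older's inequality, these sets are convex, and the suprema are locally bounded in their interiors.

\subsection{A necessary condition for silence}

This subsection is devoted to the following result.

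\begin{Theorem}\label{cond}
Let $c,\kappa,\mu_*>0$ and $\alpha_*\in(0,\infty]$. Let $\bw\in(C\cap L^\infty)(\R;H^1)$ solve $i\lambda_j\partial_tw_j+\Delta w_j-\beta_jw_j=S_j$, $1\le j\le m$. Suppose that:
\begin{itemize}
\item $\|\bw(t)\|_{H^1}=O(e^{\mu t})$ as $t\to-\infty$, for every $\mu<\mu_*$;
\item $|\bS|\lesssim|\bw|^3+\Gamma^2|\bw|+|\bG|$, where $[0,\alpha_*)\times[0,\mu_*)\subset\cA'(\bG)$ and $\Gamma$ is a finite sum of functions $e^{-\kappa|x-p_n(t)|}$ with $p_n(t)\cdot e$ bounded;
\item $\bw$ is silent in the direction $e$ beyond the speed $c$.
\end{itemize}
Then the set
$$\cO=\{(\alpha,\mu):\ 0<\alpha<\alpha_*,\ c\alpha<\mu<\mu_*\}$$
is contained in $\cA(\bw)\cap\cA'(\bS)$. For $(\alpha,\mu)\in\cO$, and with $C$ depending only on the $\lambda_j$,
\begin{equation}\label{carleman}
\sup_t\|e^{\alpha y-\mu t}\bw(t)\|_X\le C\sup_t\|e^{\alpha y-\mu t}\bS(t)\|_{X'}.
\end{equation}
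If moreover $\lambda_j=1$ and $\beta_j=0$, then
\begin{equation}\label{vanish}
\int_\R\int_{\R^3}e^{\zeta\cdot x-zt}\,\bS\,dx\,dt=0\qquad\text{whenever}\quad \zeta\in\C^3,\quad \re\zeta=\alpha e,\quad z=i\zeta\cdot\zeta,\quad(\alpha,\re z)\in\cO.
\end{equation}
\end{Theorem}

The linear estimates below are applied to one component at a time, and we write them for $\lambda_j=1$, $\beta_j=0$. In general, $e^{i\tau\Delta}$ is replaced by $e^{i\tau(\Delta-\beta_j)/\lambda_j}$ and the splitting frequencies are multiplied by $\lambda_j$, which only affects the constants.

Given $\xi_0\in\R$ and $h>0$, put $\mathcal G(\eta)=(2\pi h)^{-1/2}e^{-(\eta-\xi_0)^2/2h}$. Let $P_-$ be the Fourier multiplier with symbol $\int_{\xi_3}^\infty\mathcal G(\eta)d\eta$, and let $P_+=1-P_-$.

\begin{Lemma}\label{off}
If $\pm\tau<0$ and $\ell:=Y-Y'-2\tau\xi_0>0$, then
$$\|\mathbf 1_{y\ge Y}P_\pm e^{i\tau\Delta}\mathbf 1_{y<Y'}\|_{X'\to X}\lesssim\mathsf k(\tau)\exp\Big(-\frac{\ell^2}{2/h+8h\tau^2}\Big).$$
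\end{Lemma}

\begin{proof}
Take $\tau>0$ and $\alpha>0$. Conjugation by $e^{\alpha y}$ replaces $\xi_3$ by $\xi_3+i\alpha$. Thus $e^{\alpha y}P_-e^{i\tau\Delta}e^{-\alpha y}$ has the symbol
$$e^{-i\tau(|\xi|^2-\alpha^2)}\int_\R\mathcal G(\eta+i\alpha)\,e^{2\alpha\tau\eta}\,\big[\mathbf 1_{\xi_3<\eta}\,e^{2\alpha\tau(\xi_3-\eta)}\big]\,d\eta .$$
The bracket has supremum $1$ and variation $2$, and
$$\int|\mathcal G(\eta+i\alpha)|e^{2\alpha\tau\eta}d\eta=\exp\Big(\frac{\alpha^2}{2h}+2\alpha\tau\xi_0+2h\alpha^2\tau^2\Big).$$
By \eqref{disp}, the norm in the statement is at most $C\mathsf k(\tau)\exp\big(-\alpha\ell+\alpha^2(\frac1{2h}+2h\tau^2)\big)$, and we minimize over $\alpha$. For $P_+$ and $\tau<0$, replace $\mathbf 1_{\xi_3<\eta}$ by $\mathbf 1_{\xi_3>\eta}$.
\end{proof}

Silence carries no rate of convergence. The next lemma produces one.

\begin{Lemma}\label{first}
Under the hypotheses of Theorem \ref{cond}, for each $c'>c$ there is $\alpha>0$ such that $(\alpha,c'\alpha)\in\cA(\bw)$.
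\end{Lemma}

\begin{proof}
For $\rho>0$, define
$$Y_\rho(t)=c(t+\rho)+\sqrt{\rho(t+\rho)},\qquad K_\rho=\{t>-\rho,\ y<Y_\rho(t)\},\qquad E(\rho)=\sup_t\|\mathbf 1_{K_\rho^c}\bw(t)\|_{L^4}.$$
The sets $K_\rho$ increase with $\rho$. We have $E(\rho)\to0$ as $\rho\to\infty$: use the decay of $\bw$ for large negative times, silence for large positive times, and continuity in between.

Below, $\delta>0$ denotes small constants independent of $\rho$. Outside $K_\rho$, either $t\le-\rho/2$ or $y\ge\rho/2$. Hence the restriction of $\Gamma^2|\bw|+|\bG|$ to $K_\rho^c$ is $O(e^{-\delta\rho})$ in $X'$. Since $\||\bh|^3\|_{L^{8/7}}\le\|\bh\|_{L^2}^{1/2}\|\bh\|_{L^4}^{5/2}$, we get
\begin{equation}\label{source}
\sup_t\|\bS(t)\|_{X'}\lesssim1,\qquad\sup_t\|\mathbf 1_{K_\rho^c}\bS(t)\|_{X'}\lesssim E(\rho)^{5/2}+e^{-\delta\rho}.
\end{equation}

Fix $t>-\rho$ and set $L=t+\rho$. Define $P_\pm$ with $h=1/L$ and $2\xi_0=Y_\rho'(t)=c+\frac12\sqrt{\rho/L}$. Duhamel's formulas from $-\infty$ and from $+\infty$ give
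$$\bw(t)=-i\int_{-\infty}^tP_-e^{i(t-s)\Delta}\bS(s)\,ds+i\int_t^\infty P_+e^{i(t-s)\Delta}\bS(s)\,ds+P_+e^{it\Delta}\bw_+ .$$
On the support of $\widehat\bw_+$ we have $\xi_3\le c/2$, and there the symbol of $P_+$ is at most $e^{-(\xi_0-c/2)^2/2h}=e^{-\rho/32}$. So the last term is $O(e^{-\rho/32})$ in $H^1\subset X$.

In the integrals, we split $\bS$ according to $K_{\theta\rho}$, with $\theta=3/4$. The part outside $K_{\theta\rho}$ is estimated by \eqref{disp} and \eqref{source}. For the part inside, put $L'=s+\rho>0$ and apply Lemma \ref{off} with $\tau=L-L'$, $Y=Y_\rho(t)$ and $Y'=cL'+\sqrt{\theta\rho L'}\ge Y_{\theta\rho}(s)$. Since $2\sqrt{LL'}\le L+L'$,
$$\ell=\frac12\sqrt{\frac\rho L}\,(L+L')-\sqrt{\theta\rho L'}\ge\frac{1-\sqrt\theta}2\sqrt{\frac\rho L}\,(L+L'),\qquad \frac2h+8h\tau^2\le\frac{10(L+L')^2}L .$$
The Gaussian factor in Lemma \ref{off} is thus at most $e^{-\delta\rho}$, uniformly in $s$ and $t$. As $\mathsf k$ is integrable,
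$$\|\mathbf 1_{K_\rho^c}\bw(t)\|_X\lesssim E(3\rho/4)^{5/2}+e^{-\delta\rho}.$$
This also holds for $t\le-\rho$, by the decay in the past. For functions bounded in $L^2\cap L^4$, interpolation gives $\|\cdot\|_{L^4}\lesssim\|\cdot\|_X^{2/3}$. Therefore
\begin{equation}\label{iter}
E(\rho)\le C_0E(3\rho/4)^{5/3}+C_0e^{-\delta\rho}.
\end{equation}
Choose $\epsilon_0$ with $C_0\epsilon_0^{2/3}\le1/2$. Then choose $\rho_0$ with $E(\rho_0)\le\epsilon_0/2$ and $C_0e^{-\delta\rho_0/2}\le\epsilon_0/2$. For $\delta'\in(0,\delta/2)$ small enough, $E(\rho)\le\epsilon_0e^{-\delta'\rho}$ on $[\rho_0,4\rho_0/3]$. Since $\frac34\cdot\frac53>1$, \eqref{iter} propagates this bound to all $\rho\ge\rho_0$.

Finally, on $K_\rho$ we have $y-c't\le c'\rho+\sqrt{\rho L}-(c'-c)L\le C_1\rho$. Hence $\|\bw(t)\|_{L^4(y-c't>C_1\rho)}\lesssim e^{-\delta'\rho}$ for all $t$ and $\rho$, and any $\alpha\in(0,\delta'/C_1)$ will do.
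\end{proof}

Once some exponential decay is known, the solution inherits the decay of the source.

\begin{Lemma}\label{cont}
Let $\cD\subset\cA'(\bS)\cap\{\alpha>0\}$ be an open disc which meets the interior of $\cA(\bw)$. Then $\cD\subset\cA(\bw)$, and \eqref{carleman}, \eqref{vanish} hold with $\cD$ in place of $\cO$.
\end{Lemma}

\begin{proof}
Let $I$ be the projection of $\cD$ on the $\alpha$-axis. For $\alpha\in I$ and $\xi\in\R^3$, put $\zeta=\alpha e-i\xi$ and $z=i\zeta\cdot\zeta$, so that $\re z=2\alpha\xi_3$. With $\widetilde\bS(s,\zeta)=\int e^{\zeta\cdot x}\bS(s,x)dx$, define
$$W^-(t,\zeta)=-i\int_{-\infty}^te^{z(t-s)}\widetilde\bS(s,\zeta)\,ds,\qquad W^+(t,\zeta)=i\int_t^\infty e^{z(t-s)}\widetilde\bS(s,\zeta)\,ds.$$
The first integral converges if $\re z<\mu$ for some $(\alpha,\mu)\in\cD$, and the second if $\re z>\mu$ for some $(\alpha,\mu)\in\cD$. Both are continuous in $\zeta$ and holomorphic in $\zeta_3$. Their domains cover the strip $\re\zeta_3\in I$ and overlap where $(\alpha,\re z)\in\cD$. In the $\zeta_3$-plane, the overlap is homeomorphic to $\cD$, hence connected.

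Take a closed rectangle $I_0\times[\mu_1,\mu_2]\subset\cD\cap\cA(\bw)$ with nonempty interior. For $\alpha\in I_0$, the Fourier transform $\widetilde\bw$ of $e^{\alpha y}\bw$ satisfies $\partial_t(e^{-zt}\widetilde\bw)=-ie^{-zt}\widetilde\bS$ in the sense of distributions. As a distribution in $\xi$, $e^{-zt}\widetilde\bw$ tends to zero on $\{2\alpha\xi_3<\mu_2\}$ as $t\to-\infty$, and on $\{2\alpha\xi_3>\mu_1\}$ as $t\to+\infty$. So $\widetilde\bw$ equals $W^-$ on the first set and $W^+$ on the second. It follows that $W^+=W^-$ on an open part of the overlap, and hence on all of it. This is \eqref{vanish}.

Consequently, $W^\pm$ define a single function $W(t,\zeta)$, holomorphic in $\zeta_3$ on the whole strip. Given $(\alpha,\mu)\in\cD$, there is $\epsilon>0$ such that $\|e^{\alpha y-\mu s}\bS(s)\|_{L^1\cap L^{4/3}}\lesssim e^{-\epsilon|s|}$. We use $W^-$ for $2\alpha\xi_3<\mu$ and $W^+$ otherwise. This shows that $W(t,\cdot)$ is bounded, locally uniformly in $\alpha$. It also shows that the inverse Fourier transform $\bw_\alpha(t)$ of $\xi\mapsto W(t,\alpha e-i\xi)$ is given by
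\begin{equation}\label{repr}
e^{-\mu t}\bw_\alpha(t)=\int_\R\phi_{t-s}(D_y)\,e^{i(t-s)\Delta}\big(e^{\alpha y-\mu s}\bS(s)\big)\,ds,
\end{equation}
where
$$\phi_\tau(\xi_3)=-i\operatorname{sgn}(\tau)\,e^{i\alpha^2\tau}\,\mathbf 1_{\tau(2\alpha\xi_3-\mu)<0}\,e^{\tau(2\alpha\xi_3-\mu)}.$$
Pairing with a test function and using Cauchy's theorem, we see that $e^{-\alpha y}\bw_\alpha$ does not depend on $\alpha\in I$. For $\alpha\in I_0$ it equals $\bw$. So $\bw_\alpha=e^{\alpha y}\bw$ for all $\alpha\in I$. Applied to \eqref{repr}, the two estimates in \eqref{disp} give $(\alpha,\mu)\in\cA(\bw)$ and \eqref{carleman}, respectively.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cond}]
The convex set $\cA(\bw)$ contains $\{0\}\times[0,\mu_*)$. Let $q_0\in\cO$. By Lemma \ref{first}, $\vartheta q_0$ is an interior point of $\cA(\bw)$ for all small $\vartheta>0$. Put
$$\vartheta_*=\sup\{\vartheta\le1:\ \vartheta q_0\in\cA(\bw)\},\qquad q=\vartheta_*q_0\in\cO.$$
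By convexity, the interior of $\cA(\bw)$ contains the open segment from $0$ to $q$, as well as the open triangle with vertices $0$, $q$, $(0,\mu_*)$. In particular, it contains $q/2$, and $q-(\epsilon,0)$ for small $\epsilon\in(0,\kappa)$. For $\varphi=\alpha y-\mu t$,
$$\|e^\varphi|\bw|^3\|_{L^1\cap L^{4/3}}\le\|e^{\varphi/2}\bw\|_{L^4}^2\|\bw\|_{L^2\cap L^4},\qquad \|e^\varphi\Gamma^2\bw\|_{L^1\cap L^{4/3}}\le\|e^{\epsilon y}\Gamma^2\|_{L^{4/3}\cap L^2}\|e^{\varphi-\epsilon y}\bw\|_{L^4}.$$
Thus $\cA'(\bS)$ contains a small disc centred at $q$. By Lemma \ref{cont}, so does $\cA(\bw)$. This forces $\vartheta_*=1$, and Lemma \ref{cont} gives all the conclusions at $q_0$.
\end{proof}

\subsection{Scattering of the tail - Proof of Theorem \ref{main}}

After a rotation and a translation in time, the velocity is $ve_1$, where now $v>0$, and $p=(0,p')$ with $p'\in\R^2$. We set
$$\kappa=\kappa_2,\qquad\mu_*=\kappa v,\qquad z_0=i(\kappa-iv/2)^2=\mu_*+i(\kappa^2-v^2/4).$$
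Near the origin and for $t\to-\infty$, $\bR_2$ behaves like a multiple of $|t|^{-1}e^{z_0t}e^{-(\kappa-iv/2)x_1}$. We first study how $\bR_1$ scatters waves of this kind.

Define the radial matrices $A(x)$, $B(x)$ by $Df(\bQ_1(x))\bh=A\bh+B\overline\bh$. By gauge invariance, $Df(\bR_1)\bh=A\bh+e^{2i\kappa_1^2t}B\overline\bh$. By \eqref{tail},
\begin{equation}\label{Atail}
|A|+|B|\lesssim e^{-2\kappa_1r},\qquad A\ba_2=\mathbf d\,\frac{e^{-2\kappa_1r}}{r^2}+O\Big(\frac{e^{-3\kappa_1r}}{r^2}\Big).
\end{equation}
For $\re z>0$, let $k=\sqrt{-iz}$ and $\tilde k=\sqrt{2\kappa_1^2-k^2}$, with positive real parts. Put
$$\cV=\begin{pmatrix}A&B\\ \overline B&\overline A\end{pmatrix},\qquad \cH(z)=\begin{pmatrix}\Delta-k^2&0\\0&\Delta-\tilde k^2\end{pmatrix}-\cV .$$
Fix $\epsilon\in(0,\kappa/10)$ so small that $\re k,\re\tilde k>2\epsilon$ on a connected neighbourhood of the half-line $z_0+[0,\infty)$. Let $L^2_\epsilon=e^{\epsilon|x|}L^2$. Convolution with $e^{-kr}/4\pi r$ has norm at most $(\re k-\epsilon)^{-2}$ on $L^2_\epsilon$, and its product with $\cV$ is compact; the same holds for $\tilde k$. Hence $\cH(z)$ is invertible far out on the half-line. By the analytic Fredholm theorem, $\cH(z)^{-1}$ is a meromorphic family of bounded operators on $L^2_\epsilon$ near $z_0$. We define the scattering amplitude
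\begin{equation}\label{ampl}
T_z(\zeta,\vec\Psi)=\int e^{\zeta\cdot x}\,[\cV\vec\Psi]_1\,dx+\int e^{\zeta\cdot x}\,[\cV\,\cH(z)^{-1}\cV\vec\Psi]_1\,dx\ \in\C^m,
\end{equation}
whenever the integrals converge. Here $[\cdot]_1$ denotes the first $m$ entries. For a scalar function $\Psi$, we abbreviate $T_z(\zeta,\Psi)=T_z(\zeta,(\Psi\ba_2,0))$. We shall use the vectors
$$\zeta(z,\eta)=\big(i\eta_1,\,i\eta_2,\,\sqrt{k^2+|\eta|^2}\big),\qquad\eta\in\R^2,$$
which satisfy $i\zeta\cdot\zeta=z$. Note that $\re\zeta(z_0,0)=\kappa e$.

\begin{Lemma}[Bound-states are not transparent]\label{opaque}
Let $z$ be close to $z_0$, not a pole of $\cH^{-1}$, and such that $\re k<\kappa$. Let $\Psi$ solve $\Delta\Psi=k^2\Psi$ on $\R^3$, with $|\Psi|\lesssim e^{\kappa|x|}$. Suppose that the spherical harmonic expansion of $\Psi$ has a nonzero component of every degree. Then $T_z(\zeta(z,\eta),\Psi)$ does not vanish for all small $\eta\in\R^2$.
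\end{Lemma}

\begin{proof}
Assume that it does. Let $\Sigma=\{\zeta\in\C^3:\zeta\cdot\zeta=k^2,\ |\re\zeta|<\kappa\}$. Every solution of $\zeta\cdot\zeta=k^2$ has the form $k(\cosh s\,\theta+i\sinh s\,\theta')$ with $\theta,\theta'$ orthonormal and $s\ge0$, and $|\re\zeta|$ increases with $s$. So $\Sigma$ is a connected complex surface containing $k\mathbb S^2$. The function $T_z(\cdot,\Psi)$ is holomorphic on $\Sigma$. Near $ke_3$, the surface has coordinates $(\zeta_1,\zeta_2)$, and the function vanishes when these are purely imaginary. Hence it vanishes on $\Sigma$.

Let $\mathcal N$ be the space of solutions $\Phi=O(e^{\kappa|x|})$ of $\Delta\Phi=k^2\Phi$ such that $T_z(\cdot,\Phi)=0$ on $\Sigma$. Since $\cV$ is radial, $\mathcal N$ is invariant under rotations and under weighted averages of rotations. So it contains the component of $\Psi$ of each degree $l$. The smooth solutions of degree $l$ form an irreducible representation of $SO(3)$, and therefore all of them lie in $\mathcal N$. In particular, $\int_{\mathbb S^2}\mathcal Y(\theta)e^{k\theta\cdot x}d\theta\in\mathcal N$ for every spherical harmonic $\mathcal Y$. Thus, for $\zeta\in\Sigma$, the continuous function $\theta\mapsto T_z(\zeta,e^{k\theta\cdot x})$ vanishes on $\mathbb S^2$. As $k\mathbb S^2$ is a totally real surface in $\Sigma$, we obtain
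\begin{equation}\label{transparent}
T_z(\zeta,e^{\zeta'\cdot x})=0\qquad\text{for all }\zeta,\zeta'\in\Sigma .
\end{equation}

Now take $\zeta_\pm(s)=se_1\pm\sqrt{k^2-s^2}\,e_2$ for $0\le s<\kappa_1$. These vectors are analytic in $s$, because $\im k^2\ne0$. They belong to $\Sigma$ for small $s$. Since $\re\sqrt{k^2-s^2}\le\re k<\kappa_1$, they satisfy $|\re\zeta_\pm|\le\sqrt2\,\kappa_1$. By \eqref{Atail}, both integrals in $T_z(\zeta_+,e^{\zeta_-\cdot x})$ are real-analytic in $s\in[0,\kappa_1)$, and by \eqref{transparent} their sum is identically zero.

The second integral is bounded as $s\uparrow\kappa_1$, since each of the two exponentials is absorbed by its own factor $\cV$. The first one is
$$\int e^{2sx_1}A\ba_2\,dx=4\pi\mathbf d\int_0^\infty\frac{\sinh 2sr}{2sr}\,e^{-2\kappa_1r}dr+O(1)=\frac{\pi}s\log\Big(\frac{\kappa_1+s}{\kappa_1-s}\Big)\,\mathbf d+O(1).$$
It is unbounded, by Assumption 3. This is a contradiction.
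\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $\bu$ is silent in the direction $e$ beyond a speed $c\in(0,v)$.

\medskip
\noindent\emph{Step 1. The vanishing identity.} Put $\bw=\bu-\bR_1-\bR_2$. Then
$$i\bw_t+\Delta\bw=\bS:=f(\bu)-f(\bR_1)-f(\bR_2).$$
Let $\bG=f(\bR_1+\bR_2)-f(\bR_1)-f(\bR_2)$. By Assumption 1,
$$|\bS-\bG|\lesssim|\bw|^3+(|\bR_1|+|\bR_2|)^2|\bw|,\qquad|\bG|\lesssim|\bR_1|^2|\bR_2|+|\bR_1||\bR_2|^2 .$$
We have $|\bR_1|^2|\bR_2|\lesssim e^{-\mu_*|t|}e^{-2\kappa|x|+\kappa|x_1|}$. The other product obeys the same bound with $x-vte_1$ in place of $x$. Since $(3/2)^2+1<4$, it follows that $[0,3\kappa/2)\times[0,\mu_*)\subset\cA'(\bG)$. The $\bR_n$ are silent in the direction $e$ beyond the speed $c$, and hence so is $\bw$. Thus Theorem \ref{cond} applies with $\alpha_*=3\kappa/2$.

From now on, $(z,\eta)$ is close to $(z_0,0)$ and $\zeta=\zeta(z,\eta)$. Then $\re\zeta=\alpha e$ with $\alpha$ close to $\kappa$. Because $c\kappa<\mu_*$, identity \eqref{vanish} holds as soon as $\re z<\mu_*$.

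Decompose $\bS=\bS_0+\bS_1+\bS_2$, where
$$\bS_1=Df(\bR_1)(\bR_2+\bw),\qquad\bS_2=Df(\bR_2)(\bR_1+\bw).$$
Since $f$ vanishes to third order at $0$, the smooth function $f(a+b)-f(a)-f(b)-Df(a)b-Df(b)a$ vanishes to second order on $\{a=0\}$ and on $\{b=0\}$. So Taylor's formula gives
$$|\bS_0|\lesssim|\bw|^3+(|\bR_1|+|\bR_2|)|\bw|^2+|\bR_1||\bR_2||\bw|+|\bR_1|^2|\bR_2|^2 .$$
Now use \eqref{incoming}, the inclusion $\cO\subset\cA(\bw)$ and the inequality $|x|+|x-vte_1|\ge v|t|$. We find
\begin{equation}\label{S0}
\|\bS_0(t)\|_{L^2}+\|e^{\alpha y}\bS_0(t)\|_{L^1}\lesssim e^{5\mu_*t/4},\qquad t\le0 .
\end{equation}
Hence the contribution of $\bS_0\mathbf 1_{t<0}$ to \eqref{vanish} is holomorphic in $z$ near $z_0$. So is that of $\bS\mathbf 1_{t>0}$, because $\cO\subset\cA'(\bS)$. Setting
$$b_n(z,\eta)=\int_{-\infty}^0\int e^{\zeta\cdot x-zt}\,\bS_n\,dx\,dt,\qquad\re z<\mu_*,$$
we conclude that
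\begin{equation}\label{b1b2}
b_1(\cdot,\eta)+b_2(\cdot,\eta)\ \text{ extends holomorphically to a neighbourhood of }z_0 .
\end{equation}

\medskip
\noindent\emph{Step 2. The response of the first bound-state.} For a function $\bh(t,x)$, write
$$\bh^\sharp(z)=\int_{-\infty}^0e^{-zt}\,\big(\bh,\ e^{2i\kappa_1^2t}\,\overline\bh\big)\,dt .$$
For $\re z<\mu_*$, the integral $\bw^\sharp(z)$ converges in $H^1$, and $\bR_2^\sharp(z)$ converges in
$$Z=e^{\frac54\kappa|x_1|+\frac1{10}\kappa|x|}L^2 .$$
Transforming the equation for $\bw$ and its complex conjugate, we get
$$\cH(z)\bw^\sharp=\cV\bR_2^\sharp+(\bS_0+\bS_2)^\sharp+\big(-i\bw(0),\ i\overline{\bw(0)}\big).$$
The source $\bS_2$ is concentrated near $vte_1$. Using $e^{-\epsilon|x|}\le e^{\epsilon vt}e^{\epsilon|x-vte_1|}$ for $t\le0$, we obtain $\|\bS_2(t)\|_{L^2_\epsilon}\lesssim e^{(\mu+\epsilon v)t}$ for every $\mu<\mu_*$. Together with \eqref{S0}, this shows that $(\bS_0+\bS_2)^\sharp$ is holomorphic across $\re z=\mu_*$, with values in $L^2_\epsilon$. Since $b_1=\int e^{\zeta\cdot x}[\cV(\bR_2^\sharp+\bw^\sharp)]_1dx$, it follows that
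\begin{equation}\label{b1}
b_1(z,\eta)=T_z\big(\zeta,\bR_2^\sharp(z)\big)+\text{a function meromorphic near }z_0 .
\end{equation}
Here $T_z(\zeta,\cdot)$ is a meromorphic family of bounded linear maps $Z\to\C^m$. Indeed, $|\cV|\lesssim e^{-2\kappa|x|}$, $\alpha\le5\kappa/4$ and $\frac54\sqrt2+\frac1{10}<2$.

\medskip
\noindent\emph{Step 3. The transform of the incident tail.} Put
$$\sigma=\kappa+\frac{z-z_0}v,\qquad\gamma=\sqrt{\kappa^2-\sigma^2},\qquad\varrho=|(x_2,x_3)-p'| .$$
The integral $\int_0^\infty e^{-zt}\bR_2\,dt$ is holomorphic in $\re z>0$, with values in $Z$. Adding it to $[\bR_2^\sharp]_1$ and substituting $s=x_1-vt$, we get
$$\int_\R e^{-zt}\bR_2\,dt=\frac1v\,e^{(iv/2-\sigma)x_1}\int_\R e^{\sigma s}\,\bQ_2\big(\sqrt{s^2+\varrho^2}\big)\,ds .$$
The remainder in \eqref{tail} contributes a $Z$-valued function which is holomorphic across $\re\sigma=\kappa$. For the leading term, we use the classical formula
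$$\int_\R e^{\sigma s}\,\frac{e^{-\kappa\sqrt{s^2+\varrho^2}}}{\sqrt{s^2+\varrho^2}}\,ds=2K_0(\gamma\varrho),\qquad|\re\sigma|<\kappa,$$
where $K_0$ and, below, $I_0$ are the modified Bessel functions. If $\re\sigma=\kappa$ and $\sigma\ne\kappa$, then $\gamma^2\notin(-\infty,0]$. So $[\bR_2^\sharp]_1$ extends holomorphically across every point of the line $\re z=\mu_*$ other than $z_0$.

The last $m$ entries of $\bR_2^\sharp(z)$ are the conjugates of $[\bR_2^\sharp(\overline z+2i\kappa_1^2)]_1$. Their only singular point on the line is $\overline{z_0}+2i\kappa_1^2$. This point differs from $z_0$, because $\im z_0<\kappa^2\le\kappa_1^2$.

Finally, $K_0(\gamma\varrho)+\frac12\log(\gamma^2)I_0(\gamma\varrho)$ is an entire function of $\gamma^2$. For small $\gamma$, it is $O\big((1+|\log\varrho|)e^{\kappa\varrho/20}\big)$. Therefore, near $z_0$ and in the space $Z$,
\begin{equation}\label{log}
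\bR_2^\sharp(z)=-\frac1v\log(z_0-z)\,(\Psi_z\ba_2,0)+\text{a holomorphic function},\qquad\Psi_z=e^{(iv/2-\sigma)x_1}I_0(\gamma\varrho).
\end{equation}
The function $\Psi_z$ is holomorphic in $z$. It solves $\Delta\Psi_z=k^2\Psi_z$, since $(iv/2-\sigma)^2+\gamma^2=-iz$.

\medskip
\noindent\emph{Step 4. The second bound-state.} Pass to the frame in which $\bR_2$ is at rest at the origin. The Galilean transformation turns $b_2$, up to a factor holomorphic in $z$, into an integral of the same form as $b_1$, with $\zeta$ and $z$ replaced by
$$\zeta'=\zeta+\tfrac{iv}2e_1,\qquad z'=i\zeta'\cdot\zeta'=z-iv\eta_1-\tfrac{iv^2}4 .$$
Note that $\re\zeta'=\re\zeta$ and $\re z'=\re z$. The estimates of Step 2 only used that both profiles are $O(e^{-\kappa|x|})$. After reflecting $x_1$, we may therefore repeat that step with the two bound-states exchanged, near the point $z_0'=z_0-iv^2/4$. By the computation of Step 3, now with $\gamma^2=\kappa_1^2-\sigma^2$, the transform of the incident tail has at most two singular points on the line $\re z'=\mu_*$. The poles of the resolvent are isolated. So every point of this line which is close to $z_0'$, but different from it, is regular. In other words, for every small $\eta$ with $\eta_1\ne0$, the function $b_2(\cdot,\eta)$ extends holomorphically to a neighbourhood of $z_0$.

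\medskip
\noindent\emph{Step 5. Conclusion.} For such $\eta$, Step 4 and \eqref{b1b2}--\eqref{log} show that
$$\log(z_0-z)\;T_z(\zeta(z,\eta),\Psi_z)$$
extends meromorphically to a neighbourhood of $z_0$. The second factor is meromorphic and the logarithm is not, so the second factor vanishes identically. By continuity in $\eta$,
\begin{equation}\label{final}
T_z(\zeta(z,\eta),\Psi_z)=0\qquad\text{for all small $\eta$ and all $z\neq z_0$ close to $z_0$.}
\end{equation}
Now $\Psi_{z_0}=e^{-(\kappa-iv/2)x_1}$ has a nonzero component of every degree. By holomorphy, so does $\Psi_z$ for all $z$ outside a countable set. Choose such a $z$ with $z_0-z$ real, positive and small. Then $\sigma\in(0,\kappa)$ and $\gamma>0$, so that
$$|\Psi_z|\le e^{\sigma|x_1|+\gamma\varrho}\lesssim e^{\kappa|x|}.$$
Moreover, $k^2=\kappa^2-v^2/4-iv\sigma$ has the same real part as $(\kappa-iv/2)^2$ and a smaller modulus. Hence $\re k<\kappa$. Thus \eqref{final} contradicts Lemma \ref{opaque}, and $\bu$ is not silent. The last assertion of the theorem follows from \eqref{masssilent}.
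\end{proof}

\section{Applications}

\subsection{Outcome of a collision}

\begin{proof}[Proof of Corollary \ref{inelastic}]
If $\bu$ is global and \eqref{outgoing} holds, then $\bu$ is bounded in $H^1$ and $\bu_+=0$. By \eqref{masssilent}, it is silent in the direction $e$ beyond any speed $c>0$ larger than all the $v_n^+\cdot e$. In case 2, this contradicts Theorem \ref{main} for any $e\perp v$.

For case 1, note that the current of a bound-state at rest is integrable and divergence-free, so its momentum is zero. Conservation of momentum then gives $\sum_n\|\bR_n^+\|_{L^2}^2v_n^+\in\R v$. Choose $e$ orthogonal to $v$ and $v_1^+$. As $N\le2$, all the $v_n^+\cdot e$ vanish, and we reach the same contradiction.

Finally, let $\bu$ be axially symmetric, global and bounded in $H^1$. The two-dimensional Gagliardo--Nirenberg inequality in a meridian plane gives $\|\bu\|_{L^4(\operatorname{dist}(x,\R v)>\ell)}^4\lesssim\ell^{-1}\|\bu\|_{H^1}^4$ for $\ell\ge1$. So the second condition in the definition of silence holds for all $e\perp v$ and $c>0$. By Theorem \ref{main}, the first one fails. Hence $\bu_+\neq0$, which also settles case 3.
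\end{proof}

\subsection{Unstable bound-states}

\begin{proof}[Proof of Theorem \ref{unstable}]
Assume \eqref{tight}, and suppose that $\widehat\bu_+=0$ on $\{\xi\cdot e>0\}$. Then $\bw=\bu-\bR$ is silent in the direction $e$ beyond every speed $c>0$. Its source $\bS=f(\bu)-f(\bR)$ satisfies
$$|\bS|\lesssim V|\bw|,\qquad V=|\bu|^2+|\bR|^2\lesssim|\bw|^2+|\bR|^2 .$$
Apply Theorem \ref{cond} with $\bG=0$, $\alpha_*=\infty$, $\mu_*=\mu_0$ and $c$ arbitrarily small. For $\mu=\mu_0/2$ and all $\alpha>0$, $\ell\in\R$, we find that
$$M(\alpha,\ell)=\sup_t\|e^{\alpha(y-\ell)-\mu t}\bw(t)\|_X<\infty .$$
H\"older's inequality gives $\|V\bh\|_{X'}\lesssim\|V\|_{L^{4/3}\cap L^2}\|\bh\|_X$. Also, $e^{-\mu t}\|\bS(t)\|_{X'}$ is bounded on $\R$.

Suppose that $\bw=0$ for $y>\ell_1$, where $\ell<\ell_1\le+\infty$. Splitting $\bS$ at $y=\ell$ in \eqref{carleman}, we obtain
\begin{equation}\label{absorb}
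M(\alpha,\ell)\le C+C\,M(\alpha,\ell)\,\sup_t\|\mathbf 1_{\ell<y<\ell_1}V(t)\|_{L^{4/3}\cap L^2},
\end{equation}
with $C$ independent of $\alpha$, $\ell$ and $\ell_1$. If the supremum is at most $1/(2C)$, then $M(\alpha,\ell)\le2C$ for all $\alpha$. Letting $\alpha\to\infty$ then gives $\bw=0$ for $y>\ell$.

For $\ell_1=+\infty$ and $\ell$ large, the supremum is small. This follows from \eqref{tight}, the convergence to $\bR$ in the past, and interpolation with the $L^2$ bound. It is also small whenever $\ell_1-\ell$ is below a fixed constant, since $\|\bh\|_{L^2(\ell<y<\ell_1)}\lesssim(\ell_1-\ell)^{1/2}\|\bh\|_{H^1}$ and $H^1\subset L^6$. So $\bw$ vanishes on a half-space and then, slab by slab, everywhere. This contradicts $\bu\ne\bR$.

If the forward orbit were precompact in $L^2$, then \eqref{tight} would hold and $\bu_+$ would vanish, which we have just excluded. If $\bu$ is radial, \eqref{tight} follows from the radial Sobolev inequality.
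\end{proof}

\appendix
\section{The incoming two-soliton}

The construction follows the compactness scheme of \cite{MM0,CLC}. We include it because we need the precise exponential rate.

\begin{proof}[Proof of Proposition \ref{exist}]
Let $\mu_*=\kappa_2|v|$, $\bR=\bR_1+\bR_2$ and $\bw=\bu-\bR$. Then
$$i\bw_t+\Delta\bw=f(\bR+\bw)-f(\bR)+\bG,\qquad\|\bG(t)\|_{H^1}\lesssim e^{\mu_*t}\quad(t\le0).$$
Fix $\nu_*<\nu<\nu'<\mu_*$ and a large $T$. Consider an interval $J=[t_0,t_0+T]$, and put
$$a=\|\bw(t_0)\|_{L^2},\qquad b=\|\nabla\bw(t_0)\|_{L^2},\qquad\varepsilon=e^{\mu_*t_0}.$$
We write $o(1)$ for quantities which tend to zero with $a+b+\varepsilon$, for fixed $T$. If $a+b+\varepsilon$ is small, the local theory shows that the solution exists on $J$ and that $\sup_J\|\bw\|_{H^1}\le C_T(a+b+\varepsilon)$.

Choose functions of $x$ such that $\chi_1^2+\chi_2^2=1$, $|\nabla\chi_n|+|\Delta\chi_n|\lesssim|t_0|^{-1}$, and $\chi_n=1$ within distance $|vt_0|/4$ of the centre of $\bR_n(t_0)$. On $J$, the function $\chi_n\bw$ solves the equation linearized around $\bR_n$, up to an error of size $o(1)(a+b)+C_T\varepsilon$ in $L^2$. Galilean transformations preserve the $L^2$ norm. Hence, with $C$ independent of $T$,
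\begin{equation}\label{A1}
\sup_J\|\bw\|_{L^2}\le Ce^{\nu T}a+o(1)(a+b)+C_T\varepsilon .
\end{equation}

To control the gradient, let $\langle\cdot,\cdot\rangle$ be the real $L^2$ pairing and set
$$\mathcal E=\frac12\|\nabla\bw\|_{L^2}^2+\int\big(F(\bR+\bw)-F(\bR)\big)dx-\langle f(\bR),\bw\rangle .$$
Then $|\mathcal E-\frac12\|\nabla\bw\|_{L^2}^2|\lesssim\|\bw\|_{L^2}^2+\|\bw\|_{H^1}^4$, and
\begin{align*}
\frac{d\mathcal E}{dt}&=\langle f(\bR+\bw)-f(\bR)-Df(\bR)\bw,\ \partial_t\bR\rangle+\langle-\Delta\bw+f(\bR+\bw)-f(\bR),\,-i\bG\rangle\\
&\lesssim\|\bw\|_{L^2}^2+\|\bw\|_{H^1}^3+\|\bG\|_{H^1}\|\bw\|_{H^1}.
\end{align*}
Together with \eqref{A1}, this gives $\|\nabla\bw(t_0+T)\|_{L^2}\le2b+C_T'(a+\varepsilon)$.

Define the equivalent norm $\mathsf n(t)=\|\bw(t)\|_{L^2}+\|\nabla\bw(t)\|_{L^2}/C_T'$. If $T$ was chosen large enough, the last two estimates yield
\begin{equation}\label{A2}
\mathsf n(t_0+T)\le e^{\nu'T}\,\mathsf n(t_0)+C_Te^{\mu_*t_0}
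\end{equation}
whenever $\mathsf n(t_0)$ and $e^{\mu_*t_0}$ are small enough.

Suppose that $\mathsf n(t)=O(e^{\mu_0t})$ with $\mu_0>\nu_*$. We may take $\nu'<\mu_0$. Iterating \eqref{A2} from $-\infty$ then gives $\mathsf n(t)\lesssim e^{\mu_*t}$, which implies \eqref{incoming}.

For the existence, let $\bu_N$ be the solution with $\bu_N(-NT)=\bR(-NT)$. By \eqref{A2} and induction, $\|\bu_N(t)-\bR(t)\|_{H^1}\le Ce^{\mu_*t}$ on $[-NT,T_0]$, with $C$ and $T_0$ independent of $N$. A subsequence converges weakly in $H^1$ and strongly in $L^3_{\rm loc}$, for each $t\le T_0$, to a solution of \eqref{sys} obeying the same bound. If $p\in\R v$, all the $\bu_N$ are axially symmetric, and so is the limit.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AFS} W. K. Abou Salem, J. Fr\"ohlich and I. M. Sigal. Colliding solitons for the nonlinear Schr\"odinger equation. \emph{Comm. Math. Phys.} 291 (2009).
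\bibitem{Aks} S. O. Aks. Proof that scattering implies production in quantum field theory. \emph{J. Math. Phys.} 6 (1965).
\bibitem{Cazenave} T. Cazenave. \emph{Semilinear Schr\"odinger equations}. Courant Lecture Notes 10, AMS, 2003.
\bibitem{COS} S. Correia, F. Oliveira and J. D. Silva. Mass-transfer instability of ground-states for Hamiltonian Schr\"odinger systems. arXiv preprint, 2019.
\bibitem{CLC} R. C\^ote and S. Le Coz. High-speed excited multi-solitons in nonlinear Schr\"odinger equations. \emph{J. Math. Pures Appl.} 96 (2011).
\bibitem{CMM} R. C\^ote, Y. Martel and F. Merle. Construction of multi-soliton solutions for the $L^2$-supercritical gKdV and NLS equations. \emph{Rev. Mat. Iberoam.} 27 (2011).
\bibitem{DR} T. Duyckaerts and S. Roudenko. Threshold solutions for the focusing 3D cubic Schr\"odinger equation. \emph{Rev. Mat. Iberoam.} 26 (2010).
\bibitem{GJLS} F. Gesztesy, C. K. R. T. Jones, Y. Latushkin and M. Stanislavova. A spectral mapping theorem and invariant manifolds for nonlinear Schr\"odinger equations. \emph{Indiana Univ. Math. J.} 49 (2000).
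\bibitem{HJW} A. Hassell, Q. Jia and X. Wu. Scattering in spacetime cones for the nonlinear Schr\"odinger equation. arXiv:2610.29265.
\bibitem{Hormander} L. H\"ormander. Lower bounds at infinity for solutions of differential equations with constant coefficients. \emph{Israel J. Math.} 16 (1973).
\bibitem{IK} A. D. Ionescu and C. E. Kenig. $L^p$ Carleman inequalities and uniqueness of solutions of nonlinear Schr\"odinger equations. \emph{Acta Math.} 193 (2004).
\bibitem{KPV1} C. E. Kenig, G. Ponce and L. Vega. On unique continuation for nonlinear Schr\"odinger equations. \emph{Comm. Pure Appl. Math.} 56 (2003).
\bibitem{KPV2} C. E. Kenig, G. Ponce and L. Vega. A theorem of Paley--Wiener type for Schr\"odinger evolutions. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 47 (2014).
\bibitem{Lehmann} H. Lehmann. Analytic properties of scattering amplitudes as functions of momentum transfer. \emph{Nuovo Cimento} 10 (1958).
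\bibitem{LS} B. Liu and A. Soffer. The large time asymptotics of nonlinear multichannel Schr\"odinger equations. arXiv:2501.07732.
\bibitem{Martel} Y. Martel. Interaction of solitons from the PDE point of view. \emph{Proceedings of the ICM}, Rio de Janeiro, 2018.
\bibitem{MM0} Y. Martel and F. Merle. Multi solitary waves for nonlinear Schr\"odinger equations. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 23 (2006).
\bibitem{MM1} Y. Martel and F. Merle. Description of two soliton collision for the quartic gKdV equation. \emph{Ann. of Math.} 174 (2011).
\bibitem{MM2} Y. Martel and F. Merle. Inelastic interaction of nearly equal solitons for the quartic gKdV equation. \emph{Invent. Math.} 183 (2011).
\bibitem{MM3} Y. Martel and F. Merle. Inelasticity of soliton collisions for the 5D energy critical wave equation. \emph{Invent. Math.} 214 (2018).
\bibitem{Moutinho} A. Moutinho. Collision of two solitons for 1d nonlinear Schr\"odinger equation with the same mass. arXiv preprint, 2024.
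\bibitem{Munoz} C. Mu\~noz. On the inelastic two-soliton collision for gKdV equations with general nonlinearity. \emph{Int. Math. Res. Not.} (2010).
\bibitem{NS} K. Nakanishi and W. Schlag. Global dynamics above the ground state energy for the cubic NLS equation in 3D. \emph{Calc. Var. Partial Differential Equations} 44 (2012).
\bibitem{Perelman} G. Perelman. Two soliton collision for nonlinear Schr\"odinger equations in dimension 1. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 28 (2011).
\bibitem{Tao} T. Tao. On the asymptotic behavior of large radial data for a focusing non-linear Schr\"odinger equation. \emph{Dyn. Partial Differ. Equ.} 1 (2004).
\bibitem{ZS} V. E. Zakharov and A. B. Shabat. Exact theory of two-dimensional self-focusing and one-dimensional self-modulation of waves in nonlinear media. \emph{Soviet Physics JETP} 34 (1972).
\end{thebibliography}

\end{document}
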